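\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\ones}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cal}{\mathcal}

\begin{document}

\title[Eigenpolytope dimension and inapproximability]{Eigenpolytope Dimension and the Inapproximability of the Colin de Verdi\`ere and Hadwiger Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Colin de Verdi\`ere number of a graph cannot be approximated within any constant factor in polynomial time unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The same holds for the Hadwiger number, and for the largest dimension of the Fiedler eigenpolytope over all positive edge weights. The proof rests on a localization theorem which makes no assumption on degrees or weights: an $n\times n$ generalized Laplacian with one negative eigenvalue and corank $k$ has $k-\eps n$ disjoint principal submatrices of bounded size, each within a polynomially small error of failing to be positive definite. We use this theorem to build graphs on which all three parameters agree, up to a factor arbitrarily close to one, with a known multiple of the independence number of a given graph of bounded degree.
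\end{abstract}
\maketitle

\section{Introduction}

An \emph{eigenpolytope} of a graph is the convex hull of its vertices after they are embedded by an eigenspace \cite{Godsil}. Babecki and Shiroma \cite{BS} proved that every polytope is, up to affine equivalence, an eigenpolytope of a positively weighted graph, and derived hardness results from this. Their construction is free to use every edge. They contrast it with Izmestiev's construction \cite{Izm}, which stays on a prescribed graph but uses a Colin de Verdi\`ere matrix in place of the Laplacian. Once the graph is prescribed, the first question is how large the dimension of the polytope for the second eigenvalue can be. For Colin de Verdi\`ere matrices the answer is the \emph{Colin de Verdi\`ere number} $\mu(G)$ \cite{CdV,HLS}. For Laplacians with positive edge weights we call the answer $f(G)$. Both are at least $h(G)-1$, where the \emph{Hadwiger number} $h(G)$ is the order of a largest complete minor.

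We ask whether these numbers can be estimated efficiently. Computing $h(G)$ is NP-hard \cite{Epp}, and there is an $O(\sqrt n)$-approximation algorithm \cite{ALW}. The strongest hardness result for $h$ that we know of is Wahl\'en's \cite{Wah}, which excludes an approximation scheme, that is, ratios close to $1$. We know of no published hardness of approximation result for $\mu$ or $f$. Such a result needs an upper bound on an eigenvalue multiplicity which holds for all weights at once, and such bounds are scarce for dense graphs. A recent one underlies the counterexample to Colin de Verdi\`ere's chromatic conjecture \cite{OAI}.

Our main results are the following.
\begin{itemize}
\item Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, none of $\mu$, $f$ and $h$ can be approximated within any constant factor in polynomial time (Corollary~\ref{cor:main}). One reduction handles every parameter which lies between $h-1$ and the largest corank of a generalized Laplacian with one negative eigenvalue (Theorem~\ref{thm:gap}).
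\item A second eigenvalue of linear multiplicity is accounted for by vertex sets of bounded size, one for each dimension of the eigenspace, apart from $\eps n$ exceptions (Theorem~\ref{thm:loc}). The error is polynomially small, and the degrees and weights are arbitrary.
\item Localization gives a combinatorial criterion which bounds the multiplicity for all weights simultaneously (Theorem~\ref{thm:upper}). We construct graphs on which the bound is attained by a complete minor, up to a factor close to $1$ (Theorem~\ref{thm:construction}).
\end{itemize}

The sections are arranged as follows. Section~\ref{sec:def} defines the parameters and compares them. Section~\ref{sec:loc} proves the localization theorem, and Section~\ref{sec:upper} turns it into an upper bound. Section~\ref{sec:graphs} constructs the graphs, and Section~\ref{sec:complexity} draws the consequences for complexity.

\section{Eigenpolytopes on a Prescribed Graph}\label{sec:def}

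Let $G$ be a connected graph on $[n]$ with $n\ge2$. We write $\ones$ and $J$ for the all-ones vector and matrix, and $M_U$ for the principal submatrix of $M$ on $U$. Vectors on $U$ are extended by zero when needed. The positive and negative parts of a vector $x$ are $x_+$ and $x_-$, so $x=x_+-x_-$. A \emph{Z-matrix} is a real symmetric matrix whose off-diagonal entries are nonpositive.

\begin{definition}
Let $\cal M(G)$ be the set of Z-matrices $M$ which have exactly one negative eigenvalue and satisfy, for $u\ne v$, that $M_{uv}<0$ if and only if $uv$ is an edge.
\begin{enumerate}
\item $\kappa(G)$ is the largest corank of a matrix in $\cal M(G)$.
\item $\mu(G)$ is the largest corank of a matrix $M\in\cal M(G)$ with the \emph{Strong Arnold Property}: the only symmetric $X$ with $MX=0$ which vanishes on the diagonal and on the edges is $X=0$.
\item $f(G)$ is the largest multiplicity of the second smallest eigenvalue $\lambda_2$ of the Laplacian of $G$, over all positive edge weights.
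\end{enumerate}
\end{definition}

The eigenpolytope for $\lambda_2$, which we call the \emph{Fiedler eigenpolytope}, is the convex hull of the columns of a matrix whose rows are a basis of that eigenspace. These rows are orthogonal to $\ones$, so $f(G)$ is the largest dimension of a Fiedler eigenpolytope of $G$.

\begin{example}\label{ex:star}
On $K_n$ the numbers $\kappa$, $\mu$, $f$ and $h-1$ all equal $n-1$. They differ on the star with $n\ge4$ vertices. There $h=\mu=2$, while unit weights give $\lambda_2=1$ with multiplicity $n-2$.
\end{example}

The next lemma is standard for $\mu$. Its proof for $f$ follows the perturbation argument of \cite{CdV}.

\begin{lemma}\label{lem:sandwich}
We have $h(G)-1\le\mu(G)\le\kappa(G)$ and $h(G)-1\le f(G)\le\kappa(G)$.
\end{lemma}

\begin{proof}
The parameter $\mu$ is minor-monotone and $\mu(K_h)=h-1$ \cite{CdV,HLS}. If $L$ is a weighted Laplacian of $G$, then $L-\lambda_2I\in\cal M(G)$. It remains to prove $f(G)\ge h-1$ for $h=h(G)$.

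Enlarge the branch sets of a $K_h$ minor to a partition of $[n]$ into connected sets $V_1,\dots,V_h$, of sizes $n_1,\dots,n_h$. Give weight $1/\tau$ to the edges inside the parts, and spread a total weight $w_{ij}>0$ evenly over the edges between $V_i$ and $V_j$. The Laplacian is $L=L_0/\tau+L_1(w)$, where the kernel $\Pi$ of $L_0$ is spanned by the indicator vectors of the parts. For small $\tau>0$, the block of $L-I$ on $\Pi^\perp$ is positive definite, and its inverse is $\tau$ times a function which is smooth near $\tau=0$. Write the Schur complement $\Sigma(w,\tau)$ of this block in the basis of indicator vectors. It extends smoothly to $\tau=0$, where $\Sigma_{ij}=-w_{ij}$ for $i\ne j$.

By the implicit function theorem, for small $\tau>0$ there are positive $w_{ij}$ with $\Sigma_{ij}=-n_in_j/n$ for all $i\ne j$. Since $(L-I)\ones=-\ones$, row $i$ of $\Sigma$ sums to $-n_i$, so the same formula holds for $i=j$. Hence $L-I$ has one negative eigenvalue and corank $h-1$.
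\end{proof}

We record the classical facts about Z-matrices that we use.

\begin{lemma}\label{lem:Z}
Let $H$ be a Z-matrix.
\begin{enumerate}
\item If $g(u)=(\sum_i x_i(u)^2)^{1/2}$ for vectors $x_i$, then $g^\top Hg\le\sum_ix_i^\top Hx_i$. In particular, the least eigenvalue of $H$ has a nonnegative eigenvector.
\item If $H\succeq0$, then $x_+^\top Hx_+\le x^\top Hx$.
\item If $H\succ0$, then $K=H^{-1}$ is entrywise nonnegative. If moreover $(Hx)_u\ge0$ for all $u\ne v$, then $x\ge x_vKe_v/K_{vv}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Cauchy--Schwarz inequality applied to the off-diagonal terms. Part (2) follows from $x_+^\top Hx_-\le0$. For (3), if $Hx\ge0$ then $x_-^\top Hx_-\le x_-^\top Hx_+\le0$, so $x\ge0$. This gives $K\ge0$. Applying the same fact to $H$ with row and column $v$ deleted, and to the vector $x-x_vKe_v/K_{vv}$, gives the last claim.
\end{proof}

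\section{Localization of the Kernel}\label{sec:loc}

The goal of this section is the following theorem. We will see in Section~\ref{sec:upper} that every matrix in $\cal M(G)$ satisfies its hypothesis after a diagonal scaling.

\begin{theorem}\label{thm:loc}
For every $\eps\in(0,1)$ there is $\gamma\in(0,1)$ such that the following holds for all sufficiently large $n$. Let $M$ be an $n\times n$ Z-matrix of corank $k$ with $M+J\succeq0$. Then there are at least $k-\eps n$ pairwise disjoint sets of size at most $2/\eps$, each of which supports a nonzero vector $y\ge0$ with
\[ y^\top My\le n^{1-\gamma}\|y\|_1^2. \]
\end{theorem}

The entries of $M$ may lie on many different scales. We first treat a single scale, by counting closed walks in balls as in \cite{JTYZZ} and cutting out caps of a spectral embedding as in \cite{LOT}. We then handle all scales in a bounded number of merging rounds. Put
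\[ \rho=\eps^3/512,\qquad s=\lceil 8/(\eps\rho)\rceil,\qquad c=\eps\rho/(8s). \]
It matters that $s$ and $c$ do not depend on $r$ in the next lemma.

\begin{lemma}\label{lem:caps}
Let $B$ be a symmetric nonnegative matrix on at most $n$ indices, let $r\ge1$ be an integer, and let $Q=((I+B)/2)^r$. Suppose that $\tr Q\ge\eps n/2$, and that the principal submatrix of $B$ on each ball of radius $2r$ in the graph of $B$ has norm at most $1$. Then there are at least $cn$ pairwise disjoint sets $W$ with $|W|\le s$ and
\[ \lambda_{\min}(I-B_W)\le 2304/(\eps^3r). \]
\end{lemma}

\begin{proof}
Write $\cal E(x)=x^\top(I-B)x$. Closed walks of length at most $2r+1$ at $v$ stay in the ball of radius $2r$ about $v$, on which $(I+B)/2$ has its spectrum in $[0,1]$. For $q\in[0,1]$ we have $q^{2r}\le q^r\le1$ and $(1-q)q^r\le1/r$. Hence
\begin{equation}\label{eq:Q}
\sum_zQ_{zv}^2\le Q_{vv}\le1\qquad\text{and}\qquad \cal E(Qe_v)\le\frac2r\,Q_{vv}.
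\end{equation}
Also $Q\ge0$ entrywise and $Q_{vv}>0$. Put $b_z=\sum_vQ_{zv}^2/Q_{vv}$, so that $\sum_zb_z\le n$. At least $\eps n/4$ indices have $Q_{zz}\ge\eps/4$, and at most $\eps n/8$ have $b_z>8/\eps$. So at least $\eps n/8$ indices $z$ are \emph{good}, meaning that $Q_{zz}\ge\eps/4$ and $b_z\le8/\eps$. For a good $z$ define
\[ W_z=\{v: Q_{zv}^2\ge\rho Q_{vv}\}. \]
Then $z\in W_z$ and $|W_z|\le b_z/\rho\le s$. By \eqref{eq:Q}, each $v$ lies in at most $1/\rho$ of these sets, so at least $cn$ of them can be chosen pairwise disjoint.

Fix a good $z$ and put
\[ g(u)=\Big(\sum_{v\notin W_z}\frac{Q_{zv}^2}{Q_{vv}^2}\,Q_{vu}^2\Big)^{1/2},\qquad y=(Qe_z-g)_+. \]
For $v\notin W_z$ we have $g(v)\ge Q_{zv}$, so $y$ is supported on $W_z$. Moreover $g(z)^2\le\rho b_z\le(\eps/8)^2$, so $y(z)\ge\eps/8$. Lemma~\ref{lem:Z}(1) and \eqref{eq:Q} give $\cal E(g)\le2b_z/r\le16/(\eps r)$. The vectors $Qe_z$ and $g$ are supported on the ball of radius $2r$ about $z$, where $\cal E$ is positive semidefinite. By Lemma~\ref{lem:Z}(2) and the triangle inequality,
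\[ \sqrt{\cal E(y)}\le\sqrt{2/r}+\sqrt{16/(\eps r)}\le6/\sqrt{\eps r}. \]
Since $\|y\|^2\ge\eps^2/64$, the lemma follows.
\end{proof}

For the rest of this section $M$ is as in Theorem~\ref{thm:loc}, and
\[ \lambda=n^{1-2\gamma},\qquad H=M+\lambda I. \]
If $|U|\le\lambda/2$, then $H_U\succeq\lambda I-J\succeq(\lambda/2)I$. Thus $K^U=(H_U)^{-1}$ is nonnegative and has norm at most $2/\lambda$. We regard $K^U$ as a Gram matrix, and write $\angle_U(u,v)$ for the angle between the vectors for $u$ and $v$:
\[ \cos\angle_U(u,v)=K^U_{uv}\big/\sqrt{K^U_{uu}K^U_{vv}}. \]
These angles satisfy the triangle inequality. We call $U$ \emph{$\zeta$-tight} if all its angles are at most $\zeta$, and \emph{short} if $\lambda_{\min}(H_U)\le n^{1-\gamma}$.

Let $\cal P$ be a family of disjoint sets of size at most $\lambda/2$. On their union write $H=H_0-C$, where $H_0$ consists of the diagonal blocks $H_U$ for $U\in\cal P$, so $C\ge0$. Choose a root $o_U$ in each $U\in\cal P$, and put
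\[ y_U=K^Ue_{o_U}\big/\sqrt{K^U_{o_Uo_U}},\qquad A_{UU'}=y_U^\top Cy_{U'}. \]
Then $y_U\ge0$, the matrix $A$ is nonnegative with zero diagonal, and $I-A$ is the matrix of the form $H$ on the vectors $y_U$.

\begin{lemma}\label{lem:angles}
Suppose that the union $V$ of $\cal P$ has size at most $\lambda/2$, so that $I-A\succ0$, and let $\Gamma=(I-A)^{-1}$. Then for $U,U'\in\cal P$,
\begin{enumerate}
\item $\angle_V(u,v)\le\angle_U(u,v)$ for all $u,v\in U$, and
\item $\cos^2\angle_V(o_U,o_{U'})\ge\Gamma_{UU'}^2/(\Gamma_{UU}\Gamma_{U'U'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in V$, the vector $x=K^Ve_v$ is nonnegative and satisfies $H_0x=e_v+Cx\ge0$. If $u,v\in U$, then Lemma~\ref{lem:Z}(3) for $H_U$ gives $K^V_{uv}/K^V_{vv}\ge K^U_{uv}/K^U_{vv}$. Multiplying by the inequality with $u$ and $v$ exchanged proves (1).

For (2), take $v=o_{U'}$ and put $t_U=x(o_U)/\sqrt{K^U_{o_Uo_U}}$ for each $U\in\cal P$. Lemma~\ref{lem:Z}(3) gives $x\ge\sum_Ut_Uy_U$. For $U\ne U'$ we obtain
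\[ t_U=y_U^\top H_0x=y_U^\top Cx\ge(At)_U. \]
Lemma~\ref{lem:Z}(3) for $I-A$ now gives $t_U/t_{U'}\ge\Gamma_{UU'}/\Gamma_{U'U'}$. Exchange $U$ and $U'$ and multiply the two inequalities. The normalizing factors cancel, which leaves (2).
\end{proof}

\begin{lemma}\label{lem:merge}
For every $D\ge1$ and $\zeta'\in(0,1]$ there are $\zeta\in(0,1]$ and $\gamma_0>0$ such that the following holds for each $\gamma\in(0,\gamma_0]$ and all sufficiently large $n$. Suppose that $\cal P$ is a partition of $[n]$ into $\zeta$-tight sets of size at most $D$, of which fewer than $k-\eps n$ are short. Then $[n]$ has a partition into at most $|\cal P|-cn$ sets which are $\zeta'$-tight and have size at most $sD$.
\end{lemma}

\begin{proof}
Put $\tau=\sin^2(\zeta'/3)$. Choose an even $r$, and then $\zeta\le\zeta'/3$, so that
\[ 2^s\cdot\frac{2304}{\eps^3r}\le\tau^{3^s},\qquad 2^{-r}\le\frac{\eps}{10},\qquad 2D\zeta^2\le\frac1{10r},\qquad \cos^{2r}\zeta\ge0.9. \]
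Let $\gamma_0=1/(40r)$. Asymptotic notation refers to $n\to\infty$ with these parameters and $\gamma$ fixed.

Tightness gives $y_U(u)\ge\sqrt{K^U_{uu}}\cos\zeta$, and so
\begin{equation}\label{eq:rankone}
0\le K^U\le\cos^{-2}\zeta\cdot y_Uy_U^\top\qquad\text{entrywise.}
\end{equation}
Since $y_U^\top Hy_U=1$, we have $\|y_U\|_1^2\le D\|y_U\|^2\le2D/\lambda$. Evaluating $H+J\succeq0$ at $\sum_Ux_Uy_U$ therefore gives
\begin{equation}\label{eq:A}
x^\top Ax\le\|x\|^2+(2D/\lambda)\|x\|_1^2\qquad\text{for all }x\in\mathbb R^{\cal P}.
\end{equation}

\emph{Step 1: many eigenvalues near $1$.} The vectors $x\in\ker M$ which vanish at the roots of all short parts form a space of dimension greater than $\eps n$. Let $x$ be one of them, with restriction $x_U$ to a part $U$. If $U$ is not short, then $\lambda\|x_U\|^2\le n^{-\gamma}x_U^\top H_Ux_U$. If $U$ is short, write
\[ x(u)=\langle H_U^{1/2}x_U,\,H_U^{-1/2}e_u\rangle. \]
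The first vector is orthogonal to $H_U^{-1/2}e_{o_U}$, so $x(u)^2\le(x_U^\top H_Ux_U)K^U_{uu}\sin^2\zeta$. It follows that $\lambda\|x_U\|^2\le2D\zeta^2x_U^\top H_Ux_U$. Since $x^\top Hx=\lambda\|x\|^2$, we conclude that
\[ x^\top Cx\ge\Big(1-\frac1{10r}\Big)x^\top H_0x. \]
Thus $\tilde C=H_0^{-1/2}CH_0^{-1/2}$ has more than $\eps n$ eigenvalues which are at least $1-1/(10r)$.

\emph{Step 2: passing to a sparse matrix.} By \eqref{eq:A} with $x=\ones$, the entries of $A$ sum to $O(n^{1+2\gamma})$. The entries smaller than $n^{-3\gamma}$ therefore have sum of squares $o(n)$. There are $O(n^{1+5\gamma})$ other entries, so only $o(n)$ rows contain more than $n^{6\gamma}$ of them. Form $B$ from $A$ by setting to zero the small entries, and these rows and the corresponding columns. Form $C'$ from $C$ by setting the corresponding blocks to zero, and let $\tilde C'=H_0^{-1/2}C'H_0^{-1/2}$.

By \eqref{eq:rankone}, the block $(U,U')$ of $\tilde C$ has squared Frobenius norm
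\[ \tr(K^UC_{UU'}K^{U'}C_{U'U})\le\cos^{-4}\zeta\cdot A_{UU'}^2, \]
where $C_{UU'}$ is the corresponding block of $C$. So $\tilde C-\tilde C'$ is the sum of a matrix of squared Frobenius norm $o(n)$ and a matrix of rank $o(n)$. Consequently $\tilde C'$ has at least $\eps n-o(n)$ eigenvalues which are at least $1-1/(10r)-o(1)$. As $r$ is even,
\[ \tr\big((I+\tilde C')/2\big)^r\ge0.9\,\eps n. \]
For $j\ge1$, nonnegativity and \eqref{eq:rankone} give $\tr(\tilde C')^j=\tr(H_0^{-1}C')^j\le\cos^{-2j}\zeta\cdot\tr B^j$. Expanding the $r$-th power, we obtain
\[ \tr\big((I+B)/2\big)^r\ge\cos^{2r}\zeta\cdot(0.9\,\eps n-2^{-r}n)\ge0.72\,\eps n. \]

A ball of radius $2r$ in the graph of $B$ has $O(n^{12r\gamma})=o(\lambda)$ elements. By \eqref{eq:A} and $0\le B\le A$, the norm of $B$ on such a ball is at most $1+o(1)$. After dividing $B$ by this bound we may apply Lemma~\ref{lem:caps}. Since $B\le A$, it gives at least $cn$ disjoint families $W\subseteq\cal P$ with $|W|\le s$ and $\lambda_{\min}(I-A_W)\le2304/(\eps^3r)$.

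\emph{Step 3: merging.} Fix such a $W$, and write $d(W')=\det(I-A_{W'})$ for $W'\subseteq W$. The matrix $I-A_W$ is positive definite and $A_W\ge0$, so the eigenvalues of $I-A_W$ lie in $(0,2)$. Thus $d(W)\le\tau^{3^s}$. Also $0<d(W')\le1$ by Hadamard's inequality. Choose $W'\subseteq W$ minimal under inclusion such that $d(W')\le\tau^{3^{|W'|}}$. Then $j=|W'|$ is at least $2$. Let $\Gamma=(I-A_{W'})^{-1}$. For distinct $U,U'\in W'$, Jacobi's identity and minimality give
\[ 1-\frac{\Gamma_{UU'}^2}{\Gamma_{UU}\Gamma_{U'U'}}
=\frac{d(W')\,d(W'\setminus\{U,U'\})}{d(W'\setminus\{U\})\,d(W'\setminus\{U'\})}
\le\frac{\tau^{3^j}}{\tau^{2\cdot3^{j-1}}}\le\tau. \]
By Lemma~\ref{lem:angles}, within the union of $W'$ any two roots make an angle of at most $\zeta'/3$, and each vertex makes an angle of at most $\zeta$ with its root. So this union is $\zeta'$-tight. Merging each $W'$ into one part reduces the number of parts by at least $cn$.
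\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Use Lemma~\ref{lem:merge} with $\eps/2$ in place of $\eps$, and let $s,c$ be the corresponding constants. Put $j^*=\lceil1/c\rceil$ and $\zeta_{j^*}=1$. For $j=j^*-1,\dots,0$, let $\zeta_j$ be given by the lemma for $D=s^j$ and $\zeta'=\zeta_{j+1}$. Let $\gamma$ be the least of the resulting values of $\gamma_0$.

The partition into singletons is $\zeta_0$-tight. The lemma cannot be applied $j^*$ times in succession, because no parts would remain. So some partition has at least $k-\eps n/2$ short parts. At most $\eps n/2$ of these have size greater than $2/\eps$. On each of the others, a nonnegative least eigenvector $y$ of $H_U$ satisfies $y^\top My\le y^\top Hy\le n^{1-\gamma}\|y\|_1^2$.
\end{proof}

\begin{remark}
Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} proved that the second adjacency eigenvalue of a connected graph of bounded degree has sublinear multiplicity. With arbitrary weights the multiplicity can be linear, as Lemma~\ref{lem:sandwich} and Example~\ref{ex:star} show. Theorem~\ref{thm:loc} describes how this happens.
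\end{remark}

\section{Upper Bounds From Separated Sets}\label{sec:upper}

A \emph{packing} is a family of pairwise disjoint nonempty vertex sets. Two packings are \emph{separated} if their unions are disjoint and no edge joins them. The branch sets of a complete minor contain no separated pair. The next theorem says that small sets which can always be separated in large numbers contribute little to $\kappa$ as well.

\begin{theorem}\label{thm:upper}
For every $\eps\in(0,1)$ there are an integer $S$ and $\sigma,\beta>0$ such that the following holds for all sufficiently large $n$. Let $G$ be a connected graph on $n$ vertices, and let $\cal T$ be a family of vertex sets with two properties.
\begin{enumerate}
\item[(a)] If $W\in\cal T$, $|W|\le S$ and $v\in W$, then $v$ has at least $\eps n$ neighbors $u$ with $W\cup\{u\}\in\cal T$.
\item[(b)] Any two packings, each consisting of at least $\sigma n$ members of $\cal T$ of size at most $S+1$, have separated subpackings with at least $n^{1-\beta}$ members each.
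\end{enumerate}
Then $\kappa(G)\le\nu+\eps n$, where $\nu$ is the largest size of a packing of sets not in $\cal T$.
\end{theorem}

\begin{proof}
Take $\gamma$ from Theorem~\ref{thm:loc} for $\eps/2$, and put
\[ S=\lceil4/\eps\rceil,\qquad \sigma=\eps/(20S),\qquad \beta=\gamma/5,\qquad T=n^{1-\gamma}. \]
Suppose that $M\in\cal M(G)$ has corank greater than $\nu+\eps n$. A \emph{cluster} is a nonempty $W\in\cal T$ with $|W|\le S$ and $M_W\succ0$.

\emph{Step 1: a packing of members of $\cal T$ of size at most $S$ has fewer than $\sigma n$ members which are not clusters.} Otherwise take $\lceil\sigma n\rceil$ of them. Each such $W$ supports a nonzero $y\ge0$ with $y^\top My\le0$. Since $(S+1)\lceil\sigma n\rceil<\eps n$, property (a) lets us add to each $W$ a new vertex $u$ adjacent to the support of $y$, so that the enlarged sets form a packing in $\cal T$. As $(My)_u<0$, the form $M$ is negative at $y+te_u$ for small $t>0$. By (b), two of the enlarged sets are separated. Then $M$ has two negative eigenvalues, which is a contradiction.

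\emph{Step 2: frames and a potential.} A \emph{frame} is a vector $\pi$ such that $\pi^\top M\pi=-1$ and $m=-M\pi$ is entrywise positive. The suitably scaled Perron vector of $M$ is a frame. For any $x$, the vector $x-(m^\top x)\pi$ is $M$-orthogonal to $\pi$. Since $M$ has only one negative eigenvalue, it follows that $M+mm^\top\succeq0$. Write
\[ \langle x,y\rangle=x^\top(M+mm^\top)y,\qquad |x|=\langle x,x\rangle^{1/2}. \]
This is the Gram labeling of Kotlov, Lov\'asz and Vempala \cite{KLV}. For a cluster $W$, put
\[ e_W(\pi)=\min\{y^\top My: y\ge0\text{ is supported on }W,\ m^\top y=1\}>0. \]
By Lemma~\ref{lem:Z}(3), the minimizer is $y=e_W(\pi)(M_W)^{-1}m_W$. In particular $My\le e_W(\pi)\,m$ on $W$, and $My\le0$ elsewhere.

Apply Theorem~\ref{thm:loc} to the matrix with entries $M_{uv}/(m_um_v)$. Of the sets it gives, at least $\eps n/2$ lie in $\cal T$. By Step 1,
\begin{equation}\label{eq:many}
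\text{every frame has a packing of at least $\eps n/3$ clusters with $e_W(\pi)\le T$.}
\end{equation}
Let $p=\lceil3\sigma n\rceil$, and define
\[ \Psi(\pi)=\min\sum_{i=1}^p\log e_{W_i}(\pi), \]
where the minimum is over packings of $p$ clusters. By \eqref{eq:many}, $\Psi(\pi)\le p\log T$ for every frame. Since $pS<\eps n/3$, every member of a minimizing packing has $e_W(\pi)\le T$, for otherwise it could be replaced by a cluster from \eqref{eq:many}. We will show that $\Psi$ can always be increased by a fixed amount, which is a contradiction.

\emph{Step 3: a common direction.} Fix a frame $\pi$. By a \emph{weighted packing} we mean a packing of clusters $W_i$ together with vectors $y_i\ge0$ supported on $W_i$, such that $m^\top y_i=1$ and $y_i^\top My_i\le4T$. For a subpacking $I$, let $y_I$ be the average of its vectors. Since $M$ is a Z-matrix,
\begin{equation}\label{eq:avg}
|y_I|^2\le1+4T/|I|.
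\end{equation}
If $I$ and $I'$ are separated, then $\langle y_I,y_{I'}\rangle=1$. If in addition both have at least $n^{1-2\beta}$ members, then
\begin{equation}\label{eq:close}
|y_I-y_{I'}|\le\delta:=\sqrt8\,n^{\beta-\gamma/2}.
\end{equation}

Take the packing in \eqref{eq:many}, weighted by the minimizers. We form disjoint \emph{blocks} in it as follows. While at least $2\lceil\sigma n\rceil$ clusters are unassigned, use (b) to find separated subpackings $I,I'$ of unassigned clusters, each with at least $n^{1-\beta}$ members. Make $I'$ a block, and call $y_I$ its \emph{anchor}. There are at most $n^\beta$ blocks, and together they contain at least $3\sigma n$ clusters. By \eqref{eq:close}, any $n^{1-2\beta}$ or more clusters from one block have their average within $\delta$ of its anchor. Any $n^{1-\beta}$ clusters from the blocks include at least $n^{1-2\beta}$ from a single block.

Join two blocks if their anchors are within distance $3\delta$. Some connected component $\cal A$ contains at least $\sigma n$ clusters. Indeed, otherwise the components could be divided into two groups with at least $\sigma n$ clusters each. Then (b) would give separated sets of at least $n^{1-2\beta}$ clusters in one block of each group, and by \eqref{eq:close} these two blocks would be joined.

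Let $\bar y$ be the anchor of a block of $\cal A$. All anchors of $\cal A$ lie within $3\delta n^\beta=o(1)$ of $\bar y$. Since $\bar y$ has inner product $1$ with the average of its block, \eqref{eq:avg} gives $|\bar y|=1+o(1)$. We claim that every weighted packing $y_1,\dots,y_p$ satisfies
\begin{equation}\label{eq:dir}
\sum_{i=1}^p\langle y_i,\bar y\rangle\ge p/4.
\end{equation}
While at least $\sigma n$ of its members remain, apply (b) to these and to the clusters of $\cal A$. This gives a subpacking $I$ with at least $n^{1-\beta}$ members which is separated from at least $n^{1-2\beta}$ clusters in one block of $\cal A$. Hence $|y_I-\bar y|=o(1)$ and $\langle y_I,\bar y\rangle\ge1-o(1)$. Remove $I$ and repeat. Fewer than $\sigma n$ members are left at the end, and by \eqref{eq:avg} their sum has norm at most $(1+o(1))\sigma n$. The left side of \eqref{eq:dir} is thus at least $p-2\sigma n-o(n)$, which proves the claim.

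\emph{Step 4: moving the frame.} Put
\[ \theta=1/n,\qquad Z=(1+2\theta-\theta^2\bar y^\top M\bar y)^{1/2},\qquad \pi'=(\pi+\theta\bar y)/Z. \]
Then $\pi'^\top M\pi'=-1$. As $\bar y^\top M\bar y=o(1)$, we have $Z\ge1$ and $\log Z\ge\theta-2\theta^2$. The vector $\bar y$ is an average of at least $n^{1-\beta}\ge T$ minimizers on disjoint clusters, so $M\bar y\le m$. Therefore $m'=-M\pi'=(m-\theta M\bar y)/Z$ is positive, and $\pi'$ is a frame.

Take a packing $W_1,\dots,W_p$ which attains $\Psi(\pi')$. Let $y_i$ be the minimizer for $e_{W_i}(\pi')$, rescaled so that $m^\top y_i=1$, and put
\[ a_i=m'^\top y_i=\big(1+\theta-\theta\langle y_i,\bar y\rangle\big)/Z. \]
All inner products still refer to $\pi$. We have $y_i^\top My_i=a_i^2e_{W_i}(\pi')\le a_i^2T$, so $|y_i|\le1+a_i\sqrt T$. Hence $a_i\le1+\theta+2\theta(1+a_i\sqrt T)$, which gives $a_i\le2$. So the $y_i$ form a weighted packing and \eqref{eq:dir} applies. Moreover
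\[ e_{W_i}(\pi')\ge e_{W_i}(\pi)/a_i^2\qquad\text{and}\qquad \log a_i\le-\theta\langle y_i,\bar y\rangle+2\theta^2. \]
Summing over $i$ yields
\[ \Psi(\pi')\ge\Psi(\pi)+p\theta/2-4p\theta^2\ge\Psi(\pi)+p\theta/4. \]
Repeating Steps 3 and 4 contradicts $\Psi\le p\log T$.
\end{proof}

\section{Graphs From Independent Sets}\label{sec:graphs}

We now build graphs for which Theorem~\ref{thm:upper} and Lemma~\ref{lem:sandwich} nearly meet. Dominating sets were used as branch sets in \cite{Epp}. The use of random edges to exclude small branch sets goes back to \cite{BCE}, and blow-ups of small graphs were used to bound the Hadwiger number in \cite{Fox}. We write $\alpha(X)$ for the independence number of a graph $X$.

\begin{theorem}\label{thm:construction}
Fix $\Delta\ge1$ and $\eta>0$. There is a randomized polynomial time algorithm which takes a graph $X$ of maximum degree at most $\Delta$ and returns a connected graph $G$ and an integer $P$ with the following properties. We always have $h(G)\ge P\alpha(X)$. With probability tending to $1$ as $|V(X)|\to\infty$, we have $\kappa(G)\le(1+\eta)P\alpha(X)$.
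\end{theorem}

\begin{proof}
Put $a=\Delta+2$. Form a ground set consisting of the edges of $X$ and two new elements for each vertex, and let $N$ be its size. The \emph{star} of a vertex consists of its two new elements and its incident edges. A star has between $2$ and $a$ elements, and each element lies in one or two stars. Stars are pairwise disjoint exactly when their vertices are independent. We also have $|V(X)|\ge N/a$ and $\alpha(X)\ge N/a^2$.

Let $\eps=\min\{1/(5a),\eta/(2a^2)\}$, take $S,\sigma,\beta$ from Theorem~\ref{thm:upper}, and in this proof write $s=S+1$. Fix an integer $b\ge(3s+5)/\min\{\beta,1\}$, and put $P=N^b$ and $R=N^3$. The graph $G$ has $n=2PN$ vertices.
\begin{itemize}
\item The \emph{left} vertices form $P$ copies of the ground set, called \emph{pools}. Each pool is a clique, and there are no edges between pools.
\item The $PN$ \emph{right} vertices form an independent set, divided equally into $R$ \emph{types}.
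\item For each type, each pool and each star in that pool, choose an element of the star uniformly and independently. Join it to all right vertices of that type.
\end{itemize}
Every right vertex has a neighbor in every star, so $G$ is connected. Take $\alpha(X)$ disjoint stars in each pool, and add a different right vertex to each of them. These sets are connected and pairwise adjacent, so $h(G)\ge P\alpha(X)$.

Let $\cal T$ consist of the vertex sets which contain no star of any pool. A packing of sets outside $\cal T$ has at most $P\alpha(X)$ members, and $\eps n\le\eta P\alpha(X)$. It thus suffices to verify (a) and (b) in Theorem~\ref{thm:upper} with probability $1-o(1)$.

\emph{Property (a).} A right vertex has at least $P|V(X)|/2\ge n/(4a)$ left neighbors. A left vertex is joined to each type with probability at least $1/a$, independently over the types. By Chernoff's bound, with probability $1-o(1)$ every left vertex has at least $n/(4a)$ right neighbors. A set $W\in\cal T$ stays in $\cal T$ when we add a right vertex, or a left vertex from a pool which $W$ does not meet. If $|W|\le S$, this excludes at most $SN=o(n)$ vertices, so (a) holds.

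\emph{Property (b).} Say that a set $E$ of types \emph{misses} $W$ if no right vertex with type in $E$ is adjacent to a left vertex of $W$. If $W\in\cal T$ and $|W|\le s$, then $W$ meets at most $2s$ stars and contains none of them. So if $|E|\le s$, then $E$ misses $W$ with probability at least $q=a^{-2s^2}$. We claim that with probability $1-o(1)$ the following holds.
\begin{quote}
$(*)$ Let $E_1,\dots,E_N$ be pairwise disjoint sets of at most $s$ types. Let $W_1,\dots,W_N\in\cal T$ have size at most $s$, with no two meeting a common pool. Then some $E_i$ misses some $W_j$.
\end{quote}
Indeed, the $N^2$ events in question are independent, so $(*)$ fails with probability at most $(n+1)^{2sN}(1-q)^{N^2}=o(1)$.

Assume $(*)$, and take two packings as in (b). Choose members from them alternately, each time discarding all sets which share a vertex or a pool with the chosen one. Each choice removes at most $sN$ sets from each packing. We obtain subpackings $\cal A$ and $\cal A'$ with at least $\sigma n/(3sN)$ members each, such that no two chosen sets share a vertex or a pool.

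The \emph{signature} of a set is the set of types of its right vertices. Call a signature \emph{popular} in $\cal A$ if at least $n/N^{3s+2}$ members of $\cal A$ have it. There are at most $2N^{3s}$ signatures, so at most $2n/N^2$ members have an unpopular one. Any $2sN$ types comprise $sn/N^2$ vertices, and so meet at most that many members. Both numbers are $o(|\cal A|)$. We can therefore greedily choose pairwise disjoint popular signatures $E_1,\dots,E_{2N}$ in $\cal A$, where the empty signature may be repeated. Choose $E'_1,\dots,E'_{2N}$ in $\cal A'$ in the same way.

Let $I_{ij}$ consist of the members of $\cal A$ with signature $E_i$ which $E'_j$ misses. For each $i$, fewer than $N$ indices $j$ have $|I_{ij}|<n/N^{3s+4}$. Otherwise, after taking $N$ such indices, at least $n/N^{3s+2}-n/N^{3s+3}\ge N$ members with signature $E_i$ would be missed by none of the corresponding $E'_j$, contrary to $(*)$. So $|I_{ij}|\ge n/N^{3s+4}$ for more than half of the pairs $(i,j)$. The same holds for the family $I'_{ji}$ of members of $\cal A'$ with signature $E'_j$ which $E_i$ misses. For some pair $(i,j)$, both families thus have at least $n/N^{3s+4}\ge n^{1-\beta}$ members.

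These two families are separated. Their left vertices lie in different pools, their right vertices are distinct and nonadjacent, and the right vertices of each have no neighbor among the left vertices of the other. This proves (b).
\end{proof}

\begin{remark}
The two sides of $G$ play different roles. The right side consists of large classes of twins, which produce the large separated packings that Theorem~\ref{thm:upper} requires. The pools have independent random edges, so that a small set cannot imitate a star by taking its elements from several pools.
\end{remark}

\section{Complexity Results}\label{sec:complexity}

We reduce from the independent set problem on graphs of bounded degree, using the following theorem of Alon, Feige, Wigderson and Zuckerman.

\begin{lemma}[\cite{AFWZ}]\label{lem:afwz}
For every constant $C\ge1$ there is a constant $\Delta$ for which the following promise problem is NP-hard.

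\textbf{Input:} A graph $X$ of maximum degree at most $\Delta$ and a positive integer $\ell$.

\textbf{Question:} Is $\alpha(X)\ge\ell$, or is $\alpha(X)<\ell/C$?
\end{lemma}

\begin{theorem}\label{thm:gap}
For every constant $C\ge1$, the following promise problem is NP-hard under randomized polynomial time reductions.

\textbf{Input:} A connected graph $G$ and a positive integer $k$.

\textbf{Question:} Is $h(G)-1\ge k$, or is $\kappa(G)<k/C$?
\end{theorem}

\begin{proof}
Take an instance $(X,\ell)$ of Lemma~\ref{lem:afwz} for the constant $4C$. Instances of bounded size can be solved directly, so assume that $X$ is large. Apply Theorem~\ref{thm:construction} with $\eta=1$, and put $k=P\ell-1$. If $\alpha(X)\ge\ell$, then $h(G)-1\ge k$. If $\alpha(X)<\ell/(4C)$, then with probability at least $2/3$ we have $\kappa(G)<P\ell/(2C)\le k/C$.
\end{proof}

By Lemma~\ref{lem:sandwich}, each of $h-1$, $\mu$, $f$ and $\kappa$ is at least $k$ in the first case and less than $k/C$ in the second. As $h-1\le h\le2(h-1)$ on connected graphs with an edge, we obtain our main result.

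\begin{corollary}\label{cor:main}
Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial time algorithm, deterministic or randomized, approximates any of the following within a constant factor on connected graphs:
\begin{enumerate}
\item the Colin de Verdi\`ere number $\mu(G)$;
\item the Hadwiger number $h(G)$;
\item the largest dimension $f(G)$ of a Fiedler eigenpolytope of $G$ over all positive edge weights;
\item the largest corank $\kappa(G)$ of a matrix in $\cal M(G)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The reduction is randomized, and we do not prove the same conclusion from $\mathrm P\ne\mathrm{NP}$ alone. Randomness is used only to obtain property (a) and statement $(*)$, so an efficient deterministic construction with those two properties would suffice. The exponent $\gamma$ in Theorem~\ref{thm:loc} decreases very quickly with $\eps$, and we make no claim about ratios which grow with $n$. A wide gap remains between Corollary~\ref{cor:main} and the $O(\sqrt n)$-approximation for $h$ in \cite{ALW}.
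\end{remark}

\end{document}
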